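\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\Ascr}{\mathcal A}
\newcommand{\Escr}{\mathcal E}
\newcommand{\Fscr}{\mathcal F}
\newcommand{\Gscr}{\mathcal G}
\newcommand{\Hscr}{\mathcal H}
\newcommand{\Lscr}{\mathcal L}
\newcommand{\Mscr}{\mathcal M}
\newcommand{\Oscr}{\mathcal O}
\newcommand{\Qscr}{\mathcal Q}
\newcommand{\Vscr}{\mathcal V}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\pp}{\mathfrak p}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\cone}{cone}

\newtheorem{lemma}{Lemma}[section]
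\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\title{Rigid generators on crepant resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a Gorenstein singularity of any dimension which has both a projective crepant resolution $X$ and a non-commutative crepant resolution $\End_R(M)$. We extend $M$ to a rigid reflexive sheaf on $X$ which generates the derived category and has the same endomorphism ring. This sheaf is tilting away from a subset of codimension at least four in the base. In dimension four the only obstruction to it being tilting is a module of finite length. We do not prove that the remaining obstructions vanish.
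\end{abstract}

\maketitle

\section{Introduction}
A Gorenstein singularity $Y=\Spec R$ may be crepantly resolved in two ways. One may look for a smooth variety or Deligne--Mumford stack $X$ over $Y$ with trivial relative canonical bundle. Or one may look for a reflexive $R$-module $M$ such that $\Lambda=\End_R(M)$ is Cohen--Macaulay and has finite global dimension. Such a $\Lambda$ is a \emph{non-commutative crepant resolution} (NCCR). Van den Bergh conjectured that all resolutions of either kind are derived equivalent \cite{VdB04}. For finite quotient singularities this contains the derived McKay correspondence.

\medskip

A large class of examples comes from quasi-symmetric representations $W$ of reductive groups $G$. Here NCCRs are given by modules of covariants \cite{SVdB}, and Halpern-Leistner and Sam showed that the corresponding vector bundles on a generic GIT quotient stack are tilting \cite{HLSam}. The resulting equivalences are organized by the perverse schober of \v{S}penko and Van den Bergh \cite{Schober}.

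\medskip

In these examples the quotient stack tells us how to extend $M$ from the smooth locus of $Y$ to the resolution. If $X$ and $M$ are given independently of each other then there is no such guidance. The known general method, due to Bridgeland, King and Reid \cite{BKR,VdB04}, constructs \emph{some} resolution as a moduli space of $\Lambda$-modules, and it needs a bound on the dimensions of the fibers.

\medskip

Our purpose is to construct a good extension of $M$ to a \emph{given} $X$, with no condition on the dimension or on the fibers. We choose the order of the poles along the exceptional divisors by a slope inequality, and we call the result the \emph{balanced extension} of $M$. The precise definition is in \S\ref{sec:balanced}. The following example shows what it does.

\begin{example}\label{ex:veronese}
Let $R=k[x_1,\ldots,x_n]^{\mu_n}$ and let $X$ be the total space of $\Oscr_{\PP^{n-1}}(-n)$. The line bundles $\Oscr_X(i)$ and $\Oscr_X(j)$ extend the same reflexive $R$-module if and only if $i\equiv j \bmod n$. The balanced ones are those with $-n/2\le i<n/2$. So the balanced extension of $M=k[x_1,\ldots,x_n]$ is the usual window tilting bundle.
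\end{example}

Our main result is as follows.

\begin{theorem}\label{th:main}
Let $X\to \Spec R$ be a projective crepant resolution, by a variety or a Deligne--Mumford stack, and let $\Lambda=\End_R(M)$ be an NCCR. Then $M$ extends to a reflexive sheaf $\Mscr$ on $X$ with the following properties.
\begin{enumerate}
\item $\End_X(\Mscr)=\Lambda$.
\item $\Mscr$ classically generates $D^b(\coh X)$.
\item $\Ext^1_X(\Mscr,\Mscr)=0$.
\item For $i\ge 2$ the $R$-module $\Ext^i_X(\Mscr,\Mscr)$ is supported in codimension $\ge i+2$.
\end{enumerate}
\end{theorem}

The extension is functorial in $M$ once a polarization of $X$ is fixed; see Propositions \ref{prop:equivalence} and \ref{prop:main}. The theorem applies in particular to the NCCRs occurring in \cite{Schober} together with any projective crepant resolution of the quotient, whether or not it is a GIT quotient of $W$. For finite groups it gives the following.

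\begin{corollary}\label{cor:mckay}
Let $G\subset \SL(W)$ be finite, let $n=\dim W$ and let $X$ be a projective crepant resolution of $\Spec \Sym(W)^G$. Then $D^b(\coh X)$ is classically generated by a reflexive sheaf $\Mscr$ of rank $|G|$ with $\End_X(\Mscr)=\Sym(W)\# G$, whose higher self-extensions are confined to the degrees $2,\ldots,n-2$.
\end{corollary}

This is a partial result, and it falls short of what one really wants to know. For $n=\dim R\ge 4$ it does not give a derived equivalence between $X$ and $\Lambda$, since we make no claim that the groups $\Ext^i_X(\Mscr,\Mscr)$ with $2\le i\le n-2$ vanish. It gives an equivalence over the complement of a subset of codimension $\ge 4$. Globally it identifies $D(X)$ with the derived category of a DG algebra whose cohomology is $\Lambda$ plus a torsion part in those degrees. Remark \ref{rem:limit} explains where the method stops.

\medskip

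For $n\le 3$ the sheaf $\Mscr$ is tilting. The derived equivalence is then a theorem of Van den Bergh \cite{VdB04}, which builds on \cite{Bridgeland,BKR}. For finite quotients in dimension three the stronger statement that $X$ is a moduli space is due to Craw and Ishii \cite{CrawIshii} and to Yamagishi \cite{Yamagishi2}. We claim nothing new in these dimensions except a proof without moduli spaces or flops. In higher dimension the derived McKay correspondence is known for abelian groups \cite{Kawamata} and in the symplectic case \cite{BezrukavnikovKaledin}. For abelian groups the possible extensions of $M$ were classified by Logvinenko \cite{Logvinenko} and studied further in \cite{Yamagishi1}.

\medskip

The construction has several ancestors. Balanced sheaves are a higher dimensional analogue of the \emph{full sheaves} on resolutions of surface singularities \cite{ArtinVerdier,Esnault}. Improving a sheaf along a divisor by means of its destabilizing subsheaves is Langton's method \cite{Langton}. For the blow-up of a smooth point, Chen and Sun use it to construct ``optimal extensions'' of reflexive sheaves \cite{ChenSun}, and this is the closest earlier construction we know of. The generation statement is a variant of the Calabi--Yau trick in \cite{BKR}, adapted to a functor which is not known to be fully faithful.

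\section{Notation and conventions}\label{sec:notation}
The ground field $k$ is algebraically closed of characteristic zero. Throughout $R$ is a finitely generated normal $k$-domain of dimension $n$ and $Y=\Spec R$. Reflexive modules and sheaves are finitely generated.

By a \emph{(projective) resolution} we mean a morphism $\pi:X\to Y$ from a smooth, connected, separated Deligne--Mumford stack of finite type, such that the coarse moduli space $q:X\to \bar X$ is projective over $Y$, and such that $\pi$ is an isomorphism over an open subset $U\subset Y$ whose complement has codimension $\ge 2$. We also regard $U$ as an open subset of $X$. Note that $\Gamma(X,\Oscr_X)=R$. The variety $\bar X$ has quotient singularities, so it is normal and $\QQ$-factorial.

We fix an ample Cartier divisor $H$ on $\bar X$. We also fix a generating vector bundle $\Vscr$ on $X$, which exists by \cite{Kresch,OlssonStarr}. This means that the exact functor
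\[
\rho(\Fscr)=q_*(\Vscr^\vee\otimes \Fscr)
\]
is faithful on quasi-coherent sheaves. The pair $(H,\Vscr)$ is the \emph{polarization}. If $X$ is a variety then we take $\Vscr=\Oscr_X$, so that $\rho$ is the identity. For a Cartier divisor $D$ on $\bar X$ we write $\Fscr(D)=\Fscr\otimes q^*\Oscr(D)$.

We write $D(X)$ for the unbounded derived category of complexes with quasi-coherent cohomology. It is compactly generated by the bundles $\Vscr(jH)$, as $\rho$ is exact and faithful. Hence these bundles \emph{classically generate} $D^b(\coh X)$; i.e.\ they are not contained in a proper thick subcategory.

\medskip

The resolution is \emph{crepant} if $R$ is Gorenstein and $\omega_X\cong\pi^*\omega_Y$. In that case $\pi^!\Oscr_Y\cong\Oscr_X$, and Grothendieck duality (see \cite{Nironi} for stacks) gives
\begin{equation}\label{eq:duality}
\RHom_X(\Escr,\Fscr)\cong \RHom_R(\RHom_X(\Fscr,\Escr),R)
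\end{equation}
for $\Escr,\Fscr\in D^b(\coh X)$. This isomorphism comes from composition followed by a trace. So it respects the action of an $R$-algebra on $\Escr$ or $\Fscr$, as well as localization on $Y$.

If $R$ is Gorenstein then a non-zero reflexive module $M$ is \emph{modifying} if $\Lambda=\End_R(M)$ is a maximal Cohen--Macaulay $R$-module. The trace pairing is perfect in codimension one, so it then yields an isomorphism of bimodules
\begin{equation}\label{eq:symmetric}
\Lambda\cong \Hom_R(\Lambda,R)=\RHom_R(\Lambda,R).
\end{equation}
If moreover $\Lambda$ has finite global dimension then it is an NCCR.

An \emph{extension} of a reflexive $R$-module $M$ is a reflexive sheaf $\Mscr$ on $X$ together with an identification $\Mscr|_U=M|_U$. Then $M=\Gamma(U,\Mscr)$. We do not require $M=\Gamma(X,\Mscr)$.

\section{Balanced sheaves}\label{sec:balanced}
In this section $\pi$ is an arbitrary resolution. Crepancy plays no role in the definitions.

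\subsection{Sheaves on the fibers}\label{sec:fibers}
Let $y\in Y$ be a point, not necessarily closed, of codimension $c\ge 2$, and let $\pp\subset R$ be the corresponding prime ideal. A subscript $y$ denotes base change to $\Spec R_\pp$. Let $Z_y\subset X_y$ be the closed fiber. It has dimension $\le c-1$. Its components of dimension $c-1$ correspond to the prime divisors of $X$ \emph{centered at $y$}, i.e.\ those whose generic point maps to $y$. We denote their images in $\bar X_y$ by $E_1,\ldots,E_s$. For all but finitely many $y$ we have $s=0$.

Let $\Ascr_y$ be the abelian category of coherent sheaves on $X_y$ which are set-theoretically supported on $Z_y$. For $\Fscr\in\Ascr_y$ define $r(\Fscr)$ and $d(\Fscr)$ by
\[
\sum_i(-1)^i\length_{R_\pp} H^i(\bar X_y,\rho(\Fscr)(mH))
=r(\Fscr)\frac{m^{c-1}}{(c-1)!}+d(\Fscr)\frac{m^{c-2}}{(c-2)!}+\cdots.
\]
Both functions are additive on short exact sequences and take values in a discrete subgroup of $\QQ$. We have $r(\Fscr)\ge 0$, with equality if and only if $\Fscr$ is supported in codimension $\ge 2$ in $X_y$. Moreover
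\begin{equation}\label{eq:small}
r(\Fscr)=0\ \Longrightarrow\ d(\Fscr)\ge 0.
\end{equation}
We call $\Fscr$ \emph{pure} if all its non-zero subsheaves have $r>0$.

By Lemma \ref{lem:negative} below there are an effective Cartier divisor $D$ on $\bar X_y$ with support $\bigcup_i E_i$ and a number $\varepsilon>0$ such that
\begin{equation}\label{eq:twist}
r(\Fscr(D))=r(\Fscr),\qquad d(\Fscr(D))\le d(\Fscr)-\varepsilon r(\Fscr)
\end{equation}
for all $\Fscr\in\Ascr_y$.

\subsection{Definitions}
For a reflexive sheaf $\Mscr$ on $X$ (or on $X_y$) consider the local cohomology sheaf
\[
\Qscr_y(\Mscr)=\Hscr^1_{Z_y}(\Mscr_y).
\]
Sections of a reflexive sheaf extend across subsets of codimension $\ge2$. Therefore
\begin{equation}\label{eq:polar}
\Qscr_y(\Mscr)=\bigcup_{j\ge 0}\Mscr_y(jD)/\Mscr_y.
\end{equation}
In other words $\Qscr_y(\Mscr)$ is the sheaf of polar parts along the divisors centered at $y$.

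\begin{definition}\label{def:balanced}
A reflexive sheaf $\Mscr$ is \emph{balanced at $y$} if the following conditions hold.
\begin{enumerate}
\item[(Q)] Every quotient $\Fscr\in\Ascr_y$ of $\Mscr_y$ satisfies $d(\Fscr)\ge 0$.
\item[(S)] Every non-zero coherent subsheaf $\Fscr$ of $\Qscr_y(\Mscr)$ satisfies $d(\Fscr)<0$.
\end{enumerate}
It is \emph{balanced} if it is balanced at all points of codimension $\ge2$.
\end{definition}

If no divisor is centered at $y$ then both conditions hold automatically, by \eqref{eq:small} and \eqref{eq:polar}. The definition is designed to give
\begin{equation}\label{eq:orthogonal}
\Hom_{X_y}(\Mscr_y,\Qscr_y(\Mscr'))=0
\end{equation}
whenever $\Mscr$ and $\Mscr'$ are balanced at $y$. Indeed, the image of a non-zero map would satisfy both $d\ge0$ and $d<0$.

\subsection{Line bundles}
For line bundles the definition amounts to a closest vector problem. We explain this in the simplest case. It is not used in the proofs.

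\begin{example}
Assume that $X$ is a variety, that $\pi$ is crepant, and that $\pi$ is an isomorphism away from a closed point $y$. For a line bundle $\Lscr$ and a divisor $A$ supported on $Z_y$ put
\[
f(A)=\left(c_1(\Lscr)\cdot A+\tfrac12 A^2\right)\cdot H^{n-2}.
\]
If $A$ is effective then Riemann--Roch gives $d(\Lscr|_A)=-f(-A)$ and $d(\Lscr(A)|_A)=f(A)$. If $A_+$, $A_-$ are effective without common components then
\[
f(A_+-A_-)\le f(A_+)+f(-A_-).
\]
So if $\Lscr$ is balanced then $f\le0$. This says that among all twists $\Lscr(A)$, the bundle $\Lscr$ has the shortest projection to the span of the exceptional divisors, for the positive definite form $-A^2\cdot H^{n-2}$.

In Example \ref{ex:veronese} with $\Oscr(H)=\Oscr_X(1)$ we have $d(\Oscr_{\PP^{n-1}}(i))=i+n/2$, which gives the range stated there.
\end{example}

\section{The balanced extension of a non-commutative crepant resolution}
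\subsection{Main result}
The following two propositions together imply Theorem \ref{th:main}.

\begin{proposition}\label{prop:equivalence}
For every polarized resolution, $\Gamma(U,-)$ is an equivalence between the category of balanced sheaves on $X$ and the category of reflexive $R$-modules.
\end{proposition}

The balanced sheaf corresponding to $M$ is the \emph{balanced extension} of $M$.

\begin{proposition}\label{prop:main}
Assume that $\pi$ is crepant. Let $M$ be a modifying module, let $\Lambda=\End_R(M)$ and let $\Mscr$ be the balanced extension of $M$. Then in $D(R)$ we have
\[
\RHom_X(\Mscr,\Mscr)\cong \Lambda\oplus N,\qquad N\cong \RHom_R(N,R).
\]
Moreover,
\begin{enumerate}
\item For a prime $\pp$ of height $c$ the cohomology of $N_\pp$ is concentrated in the degrees $2,\ldots,c-2$.
\item If $\Lambda$ has finite global dimension then $\Mscr$ classically generates $D^b(\coh X)$.
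\end{enumerate}
\end{proposition}

\begin{remark}
Assume that $\Lambda$ is an NCCR. Then $\Mscr$ is a tilting object over every affine open subset of $Y\setminus\Supp N$, and $\Supp N$ has codimension $\ge4$. If $n=4$ then $N=\Ext^2_X(\Mscr,\Mscr)[-2]$ has finite length. So in that case the DG endomorphism algebra of the generator $\Mscr$ has no odd cohomology, and $\Mscr$ is tilting if and only if this one length is zero.
\end{remark}

\subsection{Existence}
\begin{lemma}\label{lem:local}
Let $\Mscr$ be a reflexive sheaf on $X_y$. There is a reflexive sheaf $\Mscr'$ on $X_y$ which is balanced at $y$ and which agrees with $\Mscr$ outside $\Supp D$.
\end{lemma}
\begin{proof}
We first arrange (Q). Let $\Fscr\in \Ascr_y$ be a quotient of $\Mscr$. Each $\pp^i\Fscr/\pp^{i+1}\Fscr$ is a quotient of a finite sum of copies of $\Mscr/\pp\Mscr$. So $\Fscr$ has a finite filtration whose subquotients are quotients of the fixed sheaf $\Mscr/\pp\Mscr\in\Ascr_y$. By Lemma \ref{lem:bounded} below we get $d(\Fscr)\ge -Cr(\Fscr)$, with $C$ independent of $\Fscr$. By \eqref{eq:twist} every quotient $\Fscr\in\Ascr_y$ of $\Mscr(-jD)$ then satisfies
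\[
d(\Fscr)\ge (j\varepsilon-C)r(\Fscr).
\]
Replacing $\Mscr$ by $\Mscr(-jD)$ with $j\gg0$, we may assume that $\Mscr$ satisfies (Q).

\medskip

Put $\Qscr=\Qscr_y(\Mscr)$ and $\Qscr_j=\Mscr(jD)/\Mscr$. The sheaves $\Qscr_j$ are pure since $\Mscr$ is reflexive, and $\Qscr_{j+1}/\Qscr_j=\Qscr_1(jD)$. By Lemma \ref{lem:bounded} and \eqref{eq:twist} there is a constant $C'$ such that every subsheaf $\Fscr$ of $\Qscr_1(jD)$ satisfies $d(\Fscr)\le (C'-j\varepsilon)r(\Fscr)$. Choose $j_0>C'/\varepsilon$. Then for $j\ge j_0$ all non-zero subsheaves of $\Qscr_{j+1}/\Qscr_j$ have $d<0$. It follows that for a coherent subsheaf $\Fscr\subset\Qscr$ we have
\begin{equation}\label{eq:cutoff}
\Fscr\not\subset \Qscr_{j_0}\ \Longrightarrow\ d(\Fscr)<d(\Fscr\cap\Qscr_{j_0}).
\end{equation}
Again by Lemma \ref{lem:bounded}, $d$ is bounded above on the subsheaves of $\Qscr_{j_0}$. As its values are discrete, $d$ attains a maximum on the coherent subsheaves of $\Qscr$. By \eqref{eq:cutoff} all maximizers lie in the noetherian sheaf $\Qscr_{j_0}$. So we may choose a maximizer $\Fscr_0$ which is maximal for inclusion. By additivity:
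\begin{enumerate}
\item[(a)] every quotient of $\Fscr_0$ has $d\ge0$;
\item[(b)] every non-zero coherent subsheaf of $\Qscr/\Fscr_0$ has $d<0$.
\end{enumerate}

Let $\Mscr'\subset \Mscr(j_0D)$ be the preimage of $\Fscr_0$. By (b) and \eqref{eq:small} the sheaf $\Mscr(j_0D)/\Mscr'$ is pure, and hence $\Mscr'$ is reflexive. We have $\Qscr_y(\Mscr')=\Qscr/\Fscr_0$, so (S) holds by (b). Finally let $\Fscr\in\Ascr_y$ be a quotient of $\Mscr'$. The image of $\Mscr$ in $\Fscr$ has $d\ge0$ as $\Mscr$ satisfies (Q). The corresponding cokernel is a quotient of $\Fscr_0$, so it has $d\ge 0$ by (a). Thus $\Mscr'$ satisfies (Q).
\end{proof}

\begin{lemma}\label{lem:existence}
Every reflexive $R$-module $M$ has a balanced extension.
\end{lemma}
\begin{proof}
Start with $\Mscr=(\pi^*M)^{\vee\vee}$. List the finitely many centers of exceptional divisors as $y_1,\ldots,y_l$, in order of non-decreasing codimension. Assume that $\Mscr$ is balanced at $y_1,\ldots,y_{i-1}$ and apply Lemma \ref{lem:local} at $y=y_i$. We obtain a sheaf $\Mscr'$ on $X_y$.

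Let $A$ be the sum of the prime divisors of $X$ centered at $y$. For $j\gg0$ we have $\Mscr(-jA)_y\subset \Mscr'\subset \Mscr(jA)_y$. Let $\Mscr''\subset\Mscr(jA)$ consist of the sections whose restriction to $X_y$ lies in $\Mscr'$. Then $\Mscr''$ is coherent, $\Mscr''_y=\Mscr'$, and $\Mscr''$ agrees with $\Mscr$ outside $A$. The associated points of $\Mscr(jA)/\Mscr''$ are generic points of $A$, so $\Mscr''$ is reflexive.

For $h<i$ the point $y_h$ is not in the closure of $y$, by our choice of ordering. So $A$ does not meet $X_{y_h}$. Hence $\Mscr''$ is balanced at $y_1,\ldots,y_i$, and we conclude by induction.
\end{proof}

\subsection{Morphisms}
\begin{lemma}\label{lem:morphisms}
If $\Mscr$, $\Mscr'$ are balanced extensions of $M$, $M'$ then $\Hom_X(\Mscr,\Mscr')=\Hom_R(M,M')$.
\end{lemma}
\begin{proof}
By reflexivity $\Hom_R(M,M')=\Hom_U(\Mscr,\Mscr')$, and this contains $\Hom_X(\Mscr,\Mscr')$. We must show that $f\in \Hom_U(\Mscr,\Mscr')$ has no pole along a prime divisor of $X$.

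Assume the contrary, and choose a polar divisor whose center $y$ has the smallest possible codimension. This codimension is $\ge 2$ since $y\notin U$. The prime divisors on $X_y$ are centered at $y$ or at points of smaller codimension. So on $X_y$ the poles of $f$ lie in $\Supp D$. By \eqref{eq:polar} we get a non-zero map $\Mscr_y\to\Qscr_y(\Mscr')$. This contradicts \eqref{eq:orthogonal}.
\end{proof}

Proposition \ref{prop:equivalence} follows from Lemmas \ref{lem:existence} and \ref{lem:morphisms}.

\subsection{Duality}
\emph{For the rest of this section $\pi$ is crepant, $M$ is modifying and $\Mscr$ is its balanced extension.} After removing a subset of codimension $\ge 2$ from $U$ we may assume that $M|_U$ is locally free. Put
\[
B=\RHom_X(\Mscr,\Mscr),\qquad N=\tau_{\ge1}B,\qquad (-)^\dagger=\RHom_R(-,R).
\]
The complex $B$ has bounded, finitely generated cohomology. By Lemma \ref{lem:morphisms} we have $\tau_{\le0}B=\Lambda$. The complex $N$ is supported on $Y\setminus U$.

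\begin{lemma}\label{lem:split}
We have $B\cong\Lambda\oplus N$ and $N\cong N^\dagger$.
\end{lemma}
\begin{proof}
Dualizing the triangle $\Lambda\to B\to N$, and using $B\cong B^\dagger$ from \eqref{eq:duality}, we obtain a triangle
\[
N^\dagger\to B\to \Lambda^\dagger.
\]
By \eqref{eq:symmetric} the composition $\Lambda\to B\to\Lambda^\dagger$ is a map between reflexive modules. It is an isomorphism over $U$, and hence it is an isomorphism. Therefore $\Lambda\to B$ is a split monomorphism with complement $N^\dagger$. Since $N=\cone(\Lambda\to B)$, both claims follow.
\end{proof}

\begin{lemma}\label{lem:rigid}
We have $H^1(N)=0$.
\end{lemma}
\begin{proof}
Assume that $\pp$ is an associated prime of $H^1(N)$. The corresponding point $y$ is not in $U$, so it has codimension $\ge2$. As $N$ lies in degrees $\ge1$ we have
\[
H^1_\pp(N_\pp)=H^0_\pp(H^1(N)_\pp)\neq0.
\]
By Lemma \ref{lem:split} this is a summand of $H^1_\pp(B_\pp)$. On the other hand
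\[
R\Gamma_\pp(B_\pp)=\RHom_{X_y}(\Mscr_y,R\underline{\Gamma}_{Z_y}\Mscr_y),
\]
and $R\underline{\Gamma}_{Z_y}\Mscr_y$ lies in degrees $\ge1$ because $\Mscr$ is torsion free. Hence
\[
H^1_\pp(B_\pp)=\Hom_{X_y}(\Mscr_y,\Qscr_y(\Mscr)),
\]
which is zero by \eqref{eq:orthogonal}. This is a contradiction.
\end{proof}

\subsection{Generation}
The sheaf $\Mscr$ is a left $\Lambda$-module. So there is an adjoint pair
\[
\Phi=-\otimes^L_\Lambda\Mscr,\qquad \Psi=\RHom_X(\Mscr,-)
\]
between the derived category of right $\Lambda$-modules and $D(X)$. Let $\epsilon:\Phi\Psi\to\mathrm{id}$ be the counit.

\begin{lemma}\label{lem:generation}
Assume that $\Lambda$ has finite global dimension. For every vector bundle $\Escr$ on $X$ the complex $\Psi\Escr$ is perfect and $\epsilon:\Phi\Psi\Escr\to\Escr$ is a split epimorphism.
\end{lemma}
\begin{proof}
The complex $\Psi\Escr$ has bounded, finitely generated cohomology, so it is perfect. By \eqref{eq:duality} and \eqref{eq:symmetric} we have isomorphisms of complexes of left $\Lambda$-modules
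\[
\RHom_X(\Escr,\Mscr)\cong(\Psi\Escr)^\dagger\cong \RHom_\Lambda(\Psi\Escr,\Lambda^\dagger)\cong\RHom_\Lambda(\Psi\Escr,\Lambda).
\]
Tensoring with a complex $P$ of right $\Lambda$-modules we get
\begin{equation}\label{eq:leftadjoint}
\RHom_X(\Escr,\Phi P)\cong \RHom_\Lambda(\Psi\Escr,P).
\end{equation}
This is natural in $P$ and compatible with localization on $Y$. Let $\eta:\Escr\to\Phi\Psi\Escr$ correspond to the identity of $\Psi\Escr$.

Over an affine open subset of $U$ the functors $\Phi$ and $\Psi$ are inverse Morita equivalences. So $\epsilon$ is an isomorphism there. The same holds for $\eta$, by \eqref{eq:leftadjoint} and Yoneda's lemma. Thus the endomorphism $\epsilon\eta$ of the vector bundle $\Escr$ is invertible over $U$. Its determinant lies in $\Gamma(X,\Oscr_X)=R$ and it is invertible outside a subset of codimension $\ge 2$ in $Y$. Hence it is a unit, and $\epsilon\eta$ is an automorphism of $\Escr$.
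\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}
The decomposition and the self-duality of $N$ are Lemma \ref{lem:split}.
\begin{enumerate}
\item By Lemma \ref{lem:rigid}, $N$ lies in degrees $\ge2$. The ring $R_\pp$ has injective dimension $c$, so $N_\pp\cong\RHom_{R_\pp}(N_\pp,R_\pp)$ lies in degrees $\le c-2$.
\item By Lemma \ref{lem:generation} every vector bundle on $X$ lies in the thick subcategory generated by $\Phi\Lambda=\Mscr$. This applies in particular to the classical generators $\Vscr(jH)$.\qed
\end{enumerate}

Corollary \ref{cor:mckay} is the case $R=\Sym(W)^G$, $M=\Sym(W)$. Here $\End_R(M)=\Sym(W)\#G$ is the standard example of an NCCR \cite[Example 1.1]{VdB04}.

\begin{remark}\label{rem:limit}
To continue the argument of Lemma \ref{lem:rigid} in the next degree one would need $H^2_\pp(B_\pp)=0$ for the primes of height $\ge4$. This group contains $\Ext^1_{X_y}(\Mscr_y,\Qscr_y(\Mscr))$. The inequalities in Definition \ref{def:balanced} exclude homomorphisms from $\Mscr_y$ to $\Qscr_y(\Mscr)$, but they say nothing about extensions.
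\end{remark}

\appendix
\section{Degrees on the fibers}
In this appendix we prove the two properties of $d$ which were used above. The notation is that of \S\ref{sec:fibers}.

\subsection{Boundedness}
\begin{lemma}\label{lem:bounded}
Let $\Gscr\in\Ascr_y$. There is a constant $C\ge 0$ with the following properties.
\begin{enumerate}
\item Every quotient $\Fscr$ of $\Gscr$ satisfies $d(\Fscr)\ge -Cr(\Fscr)$.
\item If $\Gscr$ is pure then every subsheaf $\Fscr$ of $\Gscr$ satisfies $d(\Fscr)\le Cr(\Fscr)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The sheaf $\rho(\Gscr)$ lives on a projective scheme over an artinian quotient of $R_\pp$. This ring contains a coefficient field. So we may regard $\rho(\Gscr)$ as a sheaf on a projective scheme over a field, with lengths becoming dimensions. Let $\Gscr'$ be its quotient by its maximal subsheaf of dimension $<c-1$. If $\Gscr$ is pure then $\Gscr'=\rho(\Gscr)$.

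A pure sheaf has a Harder--Narasimhan filtration for the slope $d/r$ \cite[\S1.6]{HuybrechtsLehn}. Choose $C$ such that the slopes of the factors of $\Gscr'$ lie in $[-C,C]$. Then the non-zero subsheaves of $\Gscr'$ have slope $\le C$, and its pure quotients of dimension $c-1$ have slope $\ge-C$. The lemma follows, since $\rho$ is exact and since sheaves of dimension $<c-1$ contribute non-negatively to $d$.
\end{proof}

\subsection{Negativity}
The next lemma is a form of the classical negativity of exceptional divisors.

\begin{lemma}\label{lem:negative}
There are an effective Cartier divisor $D$ on $\bar X_y$ with support $\bigcup_iE_i$ and a number $\varepsilon>0$ for which \eqref{eq:twist} holds.
\end{lemma}
\begin{proof}
If $s=0$ then we take $D=0$. So assume $s>0$. For a $\QQ$-divisor $A$ on $\bar X_y$ write
\[
\langle A,E_j\rangle=(A\cdot H^{c-2}\cdot E_j),
\]
where the intersection number is computed on the projective variety $E_j$ over the residue field of $y$. This makes sense as $\bar X$ is $\QQ$-factorial. If $A$ is effective and does not contain $E_j$, then $\langle A,E_j\rangle\ge0$, with strict inequality if and only if $A$ meets $E_j$.

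Choose $0\neq f\in\pp$ and write $\operatorname{div}(f)=\sum_i m_iE_i+A$, where $A$ contains no $E_i$. All $m_i$ are positive. Since $c\ge2$, the zero locus of $f$ is not contained in the closed fiber, so $A\neq0$. The closed fiber is connected by Zariski's main theorem. It lies in the zero locus of $f$ and, by properness, it meets every component of that locus. So the zero locus is connected, and hence every connected component of $\bigcup_iE_i$ meets $A$. We conclude that
\begin{equation}\label{eq:weak}
\Big\langle\sum_i m_iE_i,E_j\Big\rangle=-\langle A,E_j\rangle\le0
\end{equation}
for all $j$, with strict inequality for at least one $j$ in each connected component.

If the left-hand side of \eqref{eq:weak} is negative for $j$, then it remains so when we decrease $m_j$ by a small rational number. For $l\ne j$ this does not increase the left-hand side, and it strictly decreases it if $E_l$ meets $E_j$. Repeating this and clearing denominators, we find an effective Cartier divisor $D$ with support $\bigcup_i E_i$ such that $\langle D,E_j\rangle<0$ for all $j$.

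For $\Fscr\in\Ascr_y$ let $\ell_j(\Fscr)$ be the length of $\rho(\Fscr)$ at the generic point of $E_j$. These lengths do not change under twisting. By the definition of intersection numbers through Euler characteristics \cite[Chapter I]{Kleiman} we have
\[
r(\Fscr)=\sum_j\ell_j(\Fscr)\langle H,E_j\rangle,\qquad
d(\Fscr(D))-d(\Fscr)=\sum_j\ell_j(\Fscr)\langle D,E_j\rangle.
\]
So \eqref{eq:twist} holds with $\varepsilon=\min_j\big(-\langle D,E_j\rangle/\langle H,E_j\rangle\big)$.
\end{proof}

\end{document}
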